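\documentclass[a4paper,12pt]{article}
\usepackage{amssymb, amsmath}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\begin{document}

\begin{center}
{\Large\bf Pluripolar Supports for K\"ahler Classes\\[1ex] and Transcendental Morse Inequalities}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{3ex}

\noindent {\small {\bf Abstract.} Let $X$ be a compact K\"ahler manifold, possibly without divisors. We prove that every K\"ahler class on $X$ contains a closed positive current supported in a compact pluripolar set whose complement is Stein. This answers a question raised by Witt Nystr\"om and McCleerey and provides every K\"ahler manifold with a substitute for an ample divisor. We deduce that Demailly's holomorphic Morse inequalities hold in all degrees for arbitrary real $(1,\,1)$-classes on $X$, and that the corresponding asymptotic cohomology functions are locally Lipschitz. We also deduce the conjecture of Coman, Guedj and Zeriahi on the extension of $\omega$-plurisubharmonic functions from subvarieties. The current is the limit of an infinite sequence of approximations by local divisors with real coefficients, each followed by a global correction.}

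\section{Introduction}

Let $(X,\,\omega)$ be a connected compact K\"ahler manifold of dimension $n\geq 1$. We write $d^c=\frac{1}{2\pi i}(\partial-\db)$, so that $dd^c=\frac{i}{\pi}\partial\db$. A function $\psi$ is called $\omega$-psh if $\phi+\psi$ is plurisubharmonic (psh) for every local potential $\phi$ of $\omega$. When the class $\{\omega\}$ is rational, Kodaira's theorem provides a nonzero holomorphic section $s$ of a Hermitian line bundle with curvature $k\omega$. The function $\psi=\frac1k\log|s|$ is $\omega$-psh, the current $\omega+dd^c\psi$ vanishes off the divisor of $s$, and the complement of this divisor is Stein. Many arguments on projective manifolds rest on these facts. They break down on a general K\"ahler manifold, which may contain no hypersurface.

Our first result is that the same picture holds for every K\"ahler class, once the divisor is replaced by a closed pluripolar set.

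\begin{The}\label{The:main}
Let $(X,\,\omega)$ be a compact K\"ahler manifold and let $S\subset X$ be a finite set. There exists an $\omega$-psh function $\psi$, continuous as a map $X\rightarrow[-\infty,\,+\infty)$, whose polar set $P=\{\psi=-\infty\}$ does not meet $S$ and such that
$$\omega+dd^c\psi=0\quad\mbox{on } X\setminus P.$$
In particular:

\vspace{1ex}

\noindent $(i)$ the closed positive current $T=\omega+dd^c\psi$ is supported in the compact pluripolar set $P$;

\vspace{1ex}

\noindent $(ii)$ $X\setminus P$ is Stein, with strictly psh exhaustion function $-\psi$.

\vspace{1ex}

\noindent Moreover, such currents $T$ are weakly dense among the closed positive currents in $\{\omega\}$.
\end{The}

Witt Nystr\"om ([WN19]) proved the Morse inequality for differences of nef classes on projective manifolds and pointed out that a current satisfying $(i)$ could take over the role of the ample divisor. McCleerey ([McC21]) studied such currents under the name {\it plurisupported}. Tosatti ([Tos26]), who records the existence problem as open, constructed in every K\"ahler class a current supported in a closed Lebesgue null set, typically a union of real hypersurfaces. This was enough for him to extend Witt Nystr\"om's theorem to K\"ahler manifolds. The applications below need both pluripolarity and the Stein property.

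\vspace{1ex}

The first application is to holomorphic Morse inequalities. For a smooth closed real $(1,\,1)$-form $u$, let $X(u,\,j)$ be the open set where $u$ has $j$ negative and $n-j$ positive eigenvalues, and put
$$M_j(u)=\int_{X(u,\,j)}|u^n|,\qquad S_q(u)=\sum_{j\leq q}(-1)^{q-j}M_j(u),$$
with $M_j=0$ for $j\notin\{0,\dots,n\}$. If $u$ is the curvature form of a holomorphic line bundle $L$, Demailly's theorem ([Dem85]) reads
\begin{equation}\label{eqn:demailly}
\sum_{j\leq q}(-1)^{q-j}\,h^j(X,\,L^k)\leq\frac{k^n}{n!}\,S_q(u)+o(k^n).
\end{equation}
Bonavero ([Bon98]) extended it to metrics with analytic singularities, and Boucksom ([Bou02]) and Popovici ([Pop06]) treated the volume for positive curvature currents with arbitrary singularities. A central question in this circle of ideas is what remains of (\ref{eqn:demailly}) when the class of $u$ is not rational ([BDPP13, \S10], [Dem10]). There are then no cohomology groups, and one asks for non-negative numbers, depending only on the class, that obey the same inequalities. Adding the inequalities of degrees $q$ and $q+1$ for two representatives shows what has to be proved.

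\begin{The}\label{The:morse}
Let $X$ be a compact K\"ahler manifold, or a compact complex manifold bimeromorphic to one. Let $u$ and $v$ be smooth closed real $(1,\,1)$-forms in the same $\partial\db$-cohomology class. Then, for every $q$,
$$S_q(u)+S_{q+1}(v)\geq 0.$$
\end{The}

For $\alpha\in H^{1,1}(X,\,\R)$ consider, after Demailly, the infimum of $S_q$ over the smooth representatives of $\alpha$, and set
$$\sigma_q(\alpha)=\inf_{u\in\alpha}S_q(u),\qquad \widehat h^q(\alpha)=\sigma_q(\alpha)+\sigma_{q-1}(\alpha).$$
Recall that $\vol(\alpha)$ is the supremum of $\int_XT_{ac}^n$ over the closed positive currents $T\in\alpha$, where $T_{ac}$ is the absolutely continuous part, and is zero if there is no such current.

\begin{Cor}\label{Cor:hq}
Let $X$ be a compact K\"ahler manifold. The functions $\widehat h^0,\dots,\widehat h^n$ on $H^{1,1}(X,\,\R)$ are non-negative and have the following properties.

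\vspace{1ex}

\noindent $(a)$ For every smooth $u\in\alpha$ we have $\sum_{j\leq q}(-1)^{q-j}\,\widehat h^j(\alpha)\leq S_q(u)$, with equality for $q=n$, and
$$M_q(u)-M_{q-1}(u)-M_{q+1}(u)\leq\widehat h^q(\alpha)\leq M_q(u).$$

\noindent $(b)$ $\widehat h^q(-\alpha)=\widehat h^{n-q}(\alpha)$ and $\widehat h^0(\alpha)=\vol(\alpha)$.

\vspace{1ex}

\noindent $(c)$ The functions $\widehat h^q$, $\sigma_q$ and $\alpha\mapsto\inf_{u\in\alpha}M_q(u)$ are locally Lipschitz. If $\alpha$ is nef, then $\widehat h^q(\alpha)=0$ for $q>0$.
\end{Cor}

The case $q=0$ of Theorem \ref{The:morse} amounts to the inequality $\vol(\alpha)\geq M_0(u)-M_1(u)$ of [BDPP13, Conjecture 10.1(i)]. Liu, Ma, Marinescu and Qin ([LMMQ26]) proved that case on projective manifolds, on K\"ahler threefolds and under conditions on the rationally connected quotient. They also proved it on all K\"ahler manifolds under a non-vanishing hypothesis for canonical bundles. We take from their work the idea of using line bundles whose $(0,\,2)$-curvature is confined to a small set, together with a non-negative change of weight vanishing on that set. In their work the set is a neighbourhood of a divisor; here it comes from Theorem \ref{The:main}. To reach all degrees we join the two Dolbeault sequences into one exact elliptic complex. The conjecture in [BDPP13] is stated for all compact complex manifolds, and we do not settle it for those that are not bimeromorphic to a K\"ahler manifold.

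\vspace{1ex}

The second application is an extension theorem. A function $\varphi$ on a closed analytic subset $Y\subset X$ is called $\omega$-psh if $\phi+\varphi$ is locally the restriction of a psh function, $\phi$ being a local potential of $\omega$.

\begin{The}\label{The:extension}
Let $Y$ be a closed analytic subset of a compact K\"ahler manifold $(X,\,\omega)$. Every $\omega$-psh function $\varphi\not\equiv-\infty$ on $Y$ is the restriction of an $\omega$-psh function on $X$.
\end{The}

Coman, Guedj and Zeriahi proved this for Hodge classes ([CGZ13]), then for classes in the real N\'eron-Severi space, and conjectured it in general ([CGZ22]). The case of K\"ahler currents with analytic singularities on submanifolds is due to Collins and Tosatti ([CT14]).

\vspace{1ex}

Section \ref{section:prelim1} introduces the multivalued objects that replace holomorphic sections, and section \ref{section:proof1} proves Theorem \ref{The:main}. Section \ref{section:prelim2} contains a cut-off lemma and the spectral asymptotics that we need. Theorem \ref{The:morse} and Corollary \ref{Cor:hq} are proved in section \ref{section:morse}, and Theorem \ref{The:extension} in section \ref{section:extension}.

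\section{Preliminaries to Theorem \ref{The:main}}\label{section:prelim1}

\subsection{Two classical estimates}

We use the $L^2$ existence theorem of H\"ormander and Andreotti-Vesentini in the following form (see [Dem82]). Let $W$ be a Stein manifold with a K\"ahler form $\omega$, not necessarily complete, and let $w$ be a smooth function with $i\partial\db w+\mathrm{Ric}\,\omega\geq\omega$. For every smooth $\db$-closed $(0,\,1)$-form $\beta$ there is a smooth function $\xi$ such that
\begin{equation}\label{eqn:hormander}
\db\xi=\beta,\qquad\int_W|\xi|^2e^{-w}\,\omega^n\leq\int_W|\beta|^2e^{-w}\,\omega^n.
\end{equation}
We pass to pointwise bounds by the inequality (see [HW68])
\begin{equation}\label{eqn:submean}
|\xi(x)|\leq C_n\Big(r^{-n}\,\|\xi\|_{L^2(B(x,\,r))}+r\sup_{B(x,\,r)}|\db\xi|\Big),
\end{equation}
which holds for every smooth function $\xi$ on a ball $B(x,\,r)\subset\C^n$.

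\subsection{Logarithmic sections}

Fix a finite open cover $(U_\mu)$ of $X$ whose non-empty intersections are contractible, with smooth functions $\phi_\mu$ such that $\omega=dd^c\phi_\mu$ on $U_\mu$. Choose holomorphic functions $f_{\mu\nu}=-f_{\nu\mu}$ on $U_\mu\cap U_\nu$ with $\re f_{\mu\nu}=\phi_\mu-\phi_\nu$. Then
$$f_{\lambda\mu}+f_{\mu\nu}+f_{\nu\lambda}=2\pi i\,c_{\lambda\mu\nu}$$
for finitely many real constants $c_{\lambda\mu\nu}$. Let $\Gamma\subset\R$ be the $\Q$-vector space spanned by these constants and by $1$. We fix a basis $\gamma_1,\dots,\gamma_m$ of $\Gamma$ and set
\begin{equation}\label{eqn:constants}
a=\frac{1}{2(m+1)},\qquad K=1+\frac na.
\end{equation}

Let ${\mathcal O}_\Gamma$ be the quotient sheaf ${\mathcal O}_X/2\pi i\Gamma$. Its sections are multivalued holomorphic functions whose branches differ by constants in $2\pi i\Gamma$, so their real parts are single-valued. The $f_{\mu\nu}$ form a cocycle with values in ${\mathcal O}_\Gamma$.

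A {\it logarithmic section} over an open set $W\subset X$ is a family $V=(V_\mu)$ with $V_\mu\in{\mathcal O}_\Gamma(W\cap U_\mu)$ and $V_\mu-V_\nu=f_{\mu\nu}$. Logarithmic sections can be glued, and a holomorphic function can be added to a logarithmic section. If $W\subset U_\mu$, giving $V$ is the same as giving $V_\mu$. The formula $\psi_V=\re V_\mu-\phi_\mu$ defines a smooth function on $W$, and
\begin{equation}\label{eqn:flat}
\omega+dd^c\psi_V=0\quad\mbox{on } W.
\end{equation}

\begin{Def}\label{Def:gsection}
Let $g$ be a smooth function on $X$ with $\omega_g:=\omega+dd^cg>0$. A $g$-section is a logarithmic section $V$ over an open set $W$ such that $\psi_V>g$ on $W$ and $\{x\in W\,;\,\psi_V(x)\geq g(x)+t\}$ is compact for every $t>0$. Its potential is the function on $X$ equal to $\psi_V$ on $W$ and to $g$ on $X\setminus W$.
\end{Def}

\begin{Lem}\label{Lem:gsection}
$(a)$ The potential $\psi$ of a $g$-section is continuous and $\omega$-psh on $X$, and the domain $W$ is Stein.

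\noindent $(b)$ Let $S$ be a non-empty finite set. For all small $t>0$ there is a $g$-section whose potential satisfies $\psi\leq g+t$ on $X$ and $\psi=g+t$ on $S$.
\end{Lem}

\noindent {\it Proof.} $(a)$ Continuity follows from the compactness condition. The function $\phi_\mu+\psi$ is pluriharmonic on $W\cap U_\mu$. At a point outside $W$ it satisfies the submean inequality on small complex discs, since it dominates the psh function $\phi_\mu+g$ with equality at that point. Finally $-\log(\psi-g)$ is a strictly psh exhaustion of $W$, because $dd^c(g-\psi)=\omega_g$ there.

$(b)$ Near $x\in S\cap U_\mu$, Taylor's formula gives a holomorphic quadratic polynomial $Q$ in local coordinates such that $\phi_\mu+g-\re Q$ has a non-degenerate minimum at $x$, with value $0$. Take $V_\mu=Q+t$ on the component of $\{\phi_\mu+g-\re Q<t\}$ containing $x$. For small $t$ these components are relatively compact in their charts and pairwise disjoint. \hfill $\Box$

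\vspace{2ex}

The potentials in $(b)$ are the local pieces used in [Tos26, Proposition 2.1]. We shall lower $g$ to $-\infty$ while leaving the potential almost unchanged where it lies above $g$.

\section{Proof of Theorem \ref{The:main}}\label{section:proof1}

Call a coordinate ball $B$ {\it small} if it is relatively compact in a concentric coordinate ball $B_0$ contained in some $U_\mu$. The next proposition lowers $g$ over a small ball. The essential point is that the constant $K$ of (\ref{eqn:constants}), which limits the size of the step, does not depend on the section.

\begin{Prop}\label{Prop:step}
Let $h\geq0$ be a smooth function with compact support in a small ball $B$, and suppose that $\omega_g>0$ and $\omega_{g-Kh}>0$. Let $V$ be a $g$-section with potential $\psi$, and let $\delta>0$. Then there is a $(g-h+\delta)$-section whose potential $\psi'$ satisfies
$$\psi'\leq\psi+\delta\quad\mbox{on } X,\qquad\quad\psi'\geq\psi-\delta\quad\mbox{on }\{\psi\geq g+\delta\}.$$
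\end{Prop}

\noindent {\it Proof.} Note that $\omega_{g-h}>0$ by convexity. Let $W$ be the domain of $V$, let $B\Subset B_0\subset U_\mu$, and put
$$\ep=\frac{\delta}{3n+11},\qquad\rho=\psi-g,\qquad W_t=\{\rho>t\},\qquad\phi=\phi_\mu,\qquad v=\phi+\psi.$$
Thus $\rho\geq0$ is continuous on $X$, and $v$ is continuous on $B_0$ and pluriharmonic on $W\cap B_0$. Choose balls $U\Subset B'\Subset B$ with $\Supp h\subset U$, and a smooth function $0\leq\chi\leq1$ with compact support in $B'$ and equal to $1$ on $U$. Below, $k$ is a large and sufficiently divisible integer. Constants $C$ may depend on everything except $k$.

\vspace{2ex}

\noindent {\it Step 1. Rational periods.} The open set $D=W\cap B_0$ is Stein, and $D'=W_\ep\cap B$ is relatively compact in $D$. Since $v=\re V_\mu$ on $D$, the periods of the closed form $d^cv$ on $D$ lie in $\Gamma$. Its period homomorphism is therefore $\sum_j\gamma_jc_j$, with $c_j\in\mathrm{Hom}(H_1(D,\,\Z),\,\Q)$.

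There are pluriharmonic functions $p_j$ on $D$ such that $d^cp_j$ has periods $c_j$. Indeed, take a real closed $1$-form with these periods and write its $(0,\,1)$-part as $\db F$, which is possible on a Stein manifold. The form then equals $d\re F+d^c(2\pi\,\mathrm{Im}\,F)$, and we take $p_j=2\pi\,\mathrm{Im}\,F$.

Choose a small simplex in $\R^m$ with vertices $t^0,\dots,t^m\in\Q^m$, whose barycentre is so close to $\gamma=(\gamma_1,\dots,\gamma_m)$ that the barycentric coordinates $a_0,\dots,a_m$ of $\gamma$ are all $\geq a$. They are affine functions of $\gamma$ with rational coefficients, so they belong to $\Gamma$. Put $v_l=v+\sum_j(t^l_j-\gamma_j)p_j$ on $D$. If the simplex is small enough,
\begin{equation}\label{eqn:convex}
v=\sum_{l=0}^ma_lv_l,\qquad\sum_{l=0}^ma_l=1,\qquad|v_l-v|\leq\ep\quad\mbox{on } D'.
\end{equation}
The periods of $d^cv_l$ are rational, and the image of $H_1(D',\,\Z)$ in $H_1(D,\,\Z)$ is finitely generated. So for divisible $k$ there are nowhere vanishing holomorphic functions $E_l$ on $D'$ with $\log|E_l|=kv_l$.

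As $a_l/k\in\Gamma$, the sum $\sum_l\frac{a_l}{k}\log E_l$ is a well-defined section of ${\mathcal O}_\Gamma$ over $D'$. Its real part is $v$, so it differs from $V_\mu$ by an imaginary constant on each component of $D'$. After multiplying $E_0$ by a constant of modulus one on each component, we have
\begin{equation}\label{eqn:Vmu}
V_\mu=\sum_l\frac{a_l}{k}\log E_l\quad\mbox{in }{\mathcal O}_\Gamma(D').
\end{equation}

\noindent {\it Step 2. Local divisors.} This step follows the method of Duval and Sibony ([DS95]). Let $0\leq\kappa\leq1$ be a smooth function with compact support in $W_\ep$ and equal to $1$ on $W_{2\ep}$. Extended by zero, $\kappa E_l$ is smooth on $B$. Where $\db\kappa\neq0$ we have $\rho\leq2\ep$, so (\ref{eqn:convex}) gives
$$|\db(\kappa E_l)|\leq Ce^{k(\phi+g+3\ep)}\quad\mbox{on } B.$$
By (\ref{eqn:hormander}) with the weight $2k(\phi+g)$, there are functions $r_l$ on $B$ with $\db r_l=\db(\kappa E_l)$ and $\int_B|r_l|^2e^{-2k(\phi+g)}\omega^n\leq Ce^{6k\ep}$. Apply (\ref{eqn:submean}) on balls of a fixed radius on which $\phi+g$ oscillates by at most $\ep/2$. For large $k$ we get $|r_l|\leq\frac12e^{k(\phi+g+4\ep)}$ on $B'$. The functions $P_l=\kappa E_l-r_l$ are holomorphic on $B$ and satisfy, for large $k$,
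\begin{equation}\label{eqn:Pl}
|P_l|\leq e^{k(v+4\ep)}\quad\mbox{on } B',\qquad\quad|dP_l|\leq e^{k(v+5\ep)}\quad\mbox{on } U.
\end{equation}
The second bound follows from the first by Cauchy's inequalities and the uniform continuity of $v$. We also have $|P_l/E_l-1|\leq\frac12e^{-k(\rho-5\ep)}$ on $W_{2\ep}\cap B'$. With the principal branch of the logarithm, we can thus define a holomorphic function
\begin{equation}\label{eqn:f}
f=\sum_l\frac{a_l}{k}\,\mathrm{Log}\,\frac{P_l}{E_l}\quad\mbox{on } W_{5\ep}\cap B',\qquad|f|\leq e^{-k(\rho-5\ep)}.
\end{equation}
We extend $\chi f$ by zero to $W_{5\ep}$. By (\ref{eqn:f}) and Cauchy's inequalities, $\chi f$ tends to zero as $k\rightarrow+\infty$, uniformly on $W_{6\ep}$ and in $C^2$ norm on $W_{7\ep}$.

\vspace{2ex}

\noindent {\it Step 3. Approximate gluing.} On $G=U\cup W_{6\ep}$ define a continuous function with values in $[-\infty,\,+\infty)$ by
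$$\tilde\psi=\sum_l\frac{a_l}{k}\log|P_l|-\phi\quad\mbox{on } U,\qquad\quad\tilde\psi=\psi+\chi\re f\quad\mbox{on } W_{6\ep}.$$
The two formulas agree on the overlap. For large $k$,
\begin{equation}\label{eqn:tildepsi}
\tilde\psi\leq\psi+4\ep\quad\mbox{on } G,\qquad\quad|\tilde\psi-\psi|\leq\ep\quad\mbox{on } W_{6\ep}.
\end{equation}
Put $\tilde\rho=\tilde\psi-g+h$ and $\tilde W=\{x\in G\,;\,\tilde\rho(x)>11\ep\}$. We have $\tilde\rho\leq\rho+h+4\ep$, and the right-hand side is a continuous function on $X$ which is $\leq10\ep$ outside $G$. Hence $\{\tilde\rho\geq t\}$ is a compact subset of $G$ for every $t>10\ep$. The same bound shows that
$$\tilde W\subset U\cup W_{7\ep}.$$
No $P_l$ vanishes on $\tilde W\cap U$, so $\tilde\psi$ is smooth on $\tilde W$. The form $\omega+dd^c\tilde\psi$ is zero on $\tilde W\cap U$ and equals $dd^c(\chi\re f)$ on $W_{7\ep}$. Therefore
\begin{equation}\label{eqn:almostflat}
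\sup_{\tilde W}|\omega+dd^c\tilde\psi|\longrightarrow0\quad\mbox{as } k\rightarrow+\infty.
\end{equation}
For large $k$ it follows that $-\tilde\rho$ is strictly psh on $\tilde W$. Thus $\tilde W$ is Stein, with exhaustion $-\log(\tilde\rho-11\ep)$.

We shall need the gradient estimate
\begin{equation}\label{eqn:gradient}
|d\tilde\rho|\leq Ce^{k(\ep+h/a)}\quad\mbox{on }\tilde W.
\end{equation}
On $W_{7\ep}$ we even have $|d\tilde\rho|\leq C$. A point of $\tilde W\setminus W_{7\ep}$ lies in $U$. There the numbers $b_l=v+4\ep-\frac1k\log|P_l|$ are non-negative by (\ref{eqn:Pl}), and
$$\sum_la_lb_l=\rho+h+4\ep-\tilde\rho\leq h.$$
So $b_l\leq h/a$, and (\ref{eqn:Pl}) gives $|dP_l|/|P_l|\leq e^{k(\ep+h/a)}$. This proves (\ref{eqn:gradient}).

\vspace{2ex}

\noindent {\it Step 4. Global correction.} Let $\beta$ be the $\db$-closed $(0,\,1)$-form on $\tilde W$ equal to $0$ on $\tilde W\cap U$ and to $\db(\chi f)$ on $\tilde W\cap W_{7\ep}$. Consider the function
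$$\Lambda=\tilde\psi-g+Kh=\tilde\rho+\frac na\,h.$$
By (\ref{eqn:almostflat}), $dd^c(-\Lambda)\geq\frac12\,\omega_{g-Kh}$ on $\tilde W$ for large $k$. Where $\beta\neq0$ we have $h=0$, hence $\Lambda\leq\rho+\ep$. So (\ref{eqn:f}) gives $|\beta|\,e^{k\Lambda}\leq Ce^{6k\ep}$, as well as $|\beta|\leq Ce^{-2k\ep}$. By (\ref{eqn:hormander}) with the weight $-2k\Lambda$, there is a smooth function $\xi$ on $\tilde W$ with
\begin{equation}\label{eqn:xi}
\db\xi=\beta,\qquad\int_{\tilde W}|\xi|^2e^{2k\Lambda}\,\omega^n\leq Ce^{12k\ep}.
\end{equation}

Let $\tilde\rho(x)\geq12\ep$ and put $r=e^{-k(3\ep+h(x)/a)}$. We take the ball $B(x,\,r)$ in one of finitely many fixed charts. For large $k$, uniformly in $x$, we have $h/a\leq h(x)/a+\ep$ on this ball, so (\ref{eqn:gradient}) gives $|d\tilde\rho|\leq Ce^{-k\ep}/r$ on its intersection with $\tilde W$. Along a radius of the ball, $\tilde\rho$ thus changes by at most $Ce^{-k\ep}$ as long as the radius stays in $\tilde W$. Since $\{\tilde\rho\geq\frac{23}{2}\ep\}$ is compact in $\tilde W$, the radius cannot leave $\tilde W$. Hence $B(x,\,r)\subset\tilde W$, and $\Lambda\geq\Lambda(x)-\ep$ on $B(x,\,r)$. Now (\ref{eqn:submean}) and (\ref{eqn:xi}) give
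$$|\xi(x)|\leq Cr^{-n}e^{-k(\Lambda(x)-7\ep)}+Ce^{-2k\ep}=Ce^{-k(\tilde\rho(x)-(3n+7)\ep)}+Ce^{-2k\ep}.$$
The terms in $h(x)$ have cancelled, by the choice of $K$. Put $N=3n+9\geq12$, so that $\delta=(N+2)\ep$, and fix $k$ so large that
\begin{equation}\label{eqn:xismall}
|\xi|\leq\ep\quad\mbox{on }\{\tilde\rho\geq N\ep\}.
\end{equation}

\noindent {\it Step 5. The new section.} The function $\xi$ is holomorphic on $\tilde W\cap U$, and $\chi f-\xi$ is holomorphic on $\tilde W\cap W_{7\ep}$. Define
$$V'_\mu=\sum_l\frac{a_l}{k}\log P_l-\xi\quad\mbox{on }\tilde W\cap U,\qquad\quad V'=V+\chi f-\xi\quad\mbox{on }\tilde W\cap W_{7\ep}.$$
The first expression is a section of ${\mathcal O}_\Gamma$ because $a_l/k\in\Gamma$. By (\ref{eqn:Vmu}) and (\ref{eqn:f}) the two definitions agree on the overlap. We get a logarithmic section $V'$ over $\tilde W$ with $\psi_{V'}=\tilde\psi-\re\xi$, so that
$$\psi_{V'}-(g-h+\delta)=\tilde\rho-\re\xi-\delta.$$
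Restrict $V'$ to $W'=\{\tilde\rho>N\ep,\ \tilde\rho-\re\xi>\delta\}$. For $t>0$, the set of points of $W'$ where $\tilde\rho-\re\xi\geq\delta+t$ is, by (\ref{eqn:xismall}), a closed subset of the compact set $\{\tilde\rho\geq(N+1)\ep\}$. So $V'$ is a $(g-h+\delta)$-section.

Let $\psi'$ be its potential. On $W'$ we have $\psi'\leq\psi+5\ep$ by (\ref{eqn:tildepsi}) and (\ref{eqn:xismall}). Outside $W'$ we have $\psi'=g-h+\delta\leq\psi+\delta$. Finally, let $\rho(x)\geq\delta$. Then $x\in W_{6\ep}$ and $\tilde\rho(x)\geq\delta-\ep>N\ep$. At such a point $\psi'=\max\{\tilde\psi-\re\xi,\ g-h+\delta\}\geq\psi-2\ep$. \hfill $\Box$

\vspace{3ex}

\noindent {\it End of proof of Theorem \ref{The:main}.} We repeat this step indefinitely, much as in Wermer's construction of polynomial hulls without analytic structure ([Wer82]).

We may assume $S\neq\emptyset$. Let $g_0$ be any smooth function with $\omega_{g_0}>0$. Let $\theta_1,\dots,\theta_p$ be a partition of unity with supports in small balls, and choose $c>0$ such that
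$$\omega_{g_0}-\sum_ls_l\,dd^c\theta_l>0\qquad\mbox{whenever } 0\leq s_l\leq Kc.$$
Let $(h_j)_{j\geq1}$ be the periodic sequence $c\theta_1,\dots,c\theta_p,\,c\theta_1,\dots$. Let $\psi_0$ be the potential of a $g_0$-section given by Lemma \ref{Lem:gsection}$(b)$ for a small $t>0$. Put
$$\delta_j=2^{-j-2}\,t\quad(j\geq0),\qquad\quad g_j=g_{j-1}-h_j+\delta_j\quad(j\geq1).$$
Any $p$ consecutive $h_j$ add up to the constant $c$. Hence $g_j\rightarrow-\infty$ uniformly, and $\omega_{g_{j-1}}$ and $\omega_{g_{j-1}-Kh_j}$ are positive for every $j\geq1$. Proposition \ref{Prop:step} yields, by induction, $g_j$-sections whose potentials satisfy
$$\psi_j\leq\psi_{j-1}+\delta_j\quad\mbox{on } X,\qquad\quad\psi_j\geq\psi_{j-1}-\delta_j\quad\mbox{on }\{\psi_{j-1}\geq g_{j-1}+\delta_j\}.$$
Since $\delta_{j-1}=2\delta_j$, the continuous $\omega$-psh functions $\psi_j+\delta_j$ decrease. Let $\psi$ be their limit.

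Consider the open sets $\Omega_j=\{\psi_j>g_j+2\delta_j\}$. We have $S\subset\Omega_0$. On $\Omega_{j-1}$,
$$\psi_j-g_j\geq\psi_{j-1}-g_{j-1}-2\delta_j>2\delta_j,$$
so the $\Omega_j$ increase. Consequently the sequence $(\psi_l)$ converges uniformly on each $\Omega_j$, and $|\psi-\psi_j|\leq\delta_j$ there. In particular $\psi\not\equiv-\infty$, so $\psi$ is $\omega$-psh. By (\ref{eqn:flat}), $\psi$ is smooth and $\omega+dd^c\psi=0$ on $\Omega=\bigcup_j\Omega_j$. Outside $\Omega$ we have $\psi\leq g_j+3\delta_j$ for all $j$, so $\psi=-\infty$. Thus $P=X\setminus\Omega$, and $\psi$ is continuous at the points of $P$ because it is upper semicontinuous. Properties $(i)$ and $(ii)$ follow.

It remains to prove density. The function just constructed satisfies $\psi\leq g_0+2t$ on $X$ and $\psi\geq g_0$ on $S$. Let $t\rightarrow0$ while $S$ increases to a dense subset of $X$. The resulting functions form a relatively compact family in $L^1(X)$. Any $\omega$-psh limit is $\leq g_0$. By Hartogs' lemma it is $\geq g_0$ on a dense set, hence everywhere by upper semicontinuity. So these functions converge to $g_0$. This suffices, since every $\omega$-psh function is a decreasing limit of smooth functions $g_0$ with $\omega_{g_0}>0$ ([Dem92], [BK07]). \hfill $\Box$

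\section{Preliminaries to Theorem \ref{The:morse}}\label{section:prelim2}

In this section and the next, $\psi$ and $P$ are given by Theorem \ref{The:main}.

\subsection{Cutting off near the polar set}

Let $\vartheta$ be a smooth convex function on $\R$, constant near $-\infty$ and with $\vartheta'=1$ near $+\infty$. Then $\vartheta\circ\psi$ is smooth on $X$, and
\begin{equation}\label{eqn:truncation}
\omega+dd^c(\vartheta\circ\psi)=(1-\vartheta'(\psi))\,\omega+\vartheta''(\psi)\,d\psi\wedge d^c\psi
\end{equation}
is a semipositive form in $\{\omega\}$. We also recall that $|\gamma^n|\leq\beta^n$ if $\gamma$ and $\beta$ are real $(1,\,1)$-forms with $-\beta\leq\gamma\leq\beta$.

The next lemma changes the representative of a class near $P$ at a negligible cost. For a divisor in place of $P$, compare [LMMQ26, Lemma 2.4].

\begin{Lem}\label{Lem:cutoff}
Let $u=v+dd^cf$, with $f$ and $v$ smooth. Let $\chi:\R\rightarrow[0,\,1]$ be smooth, equal to $0$ on $(-\infty,\,-2]$ and to $1$ on $[-1,\,+\infty)$. Put $f_R=\chi(\psi/R)\,f$ and $u_R=v+dd^cf_R$. Then $u_R=v$ on $\{\psi\leq-2R\}$, and $M_j(u_R)\rightarrow M_j(u)$ for every $j$ as $R\rightarrow+\infty$.
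\end{Lem}

\noindent {\it Proof.} The first assertion is clear. As $u_R=u$ on $\{\psi\geq-R\}$ and $P$ has measure zero, it is enough to show that $\int_{A_R}|u_R^n|\rightarrow0$, where $A_R=\{-2R<\psi<-R\}$. On $A_R$ we have $dd^c\psi=-\omega$. Expanding $dd^cf_R$ and using the Cauchy-Schwarz inequality for the mixed terms, we get for $R\geq1$
$$\pm u_R\leq C\,(\omega+R^{-2}\,d\psi\wedge d^c\psi),\qquad|u_R^n|\leq C\,(\omega^n+R^{-2}\,d\psi\wedge d^c\psi\wedge\omega^{n-1}),$$
with $C$ independent of $R$. Fix $\vartheta$ as above with $\vartheta''>0$ on $[-2,\,-1]$. Apply (\ref{eqn:truncation}) to $s\mapsto R\,\vartheta(s/R)$ and integrate against $\omega^{n-1}$. This gives $\int_{A_R}d\psi\wedge d^c\psi\wedge\omega^{n-1}\leq CR$, and the lemma follows. \hfill $\Box$

\subsection{Small eigenvalues}

We use Demailly's spectral theorem in the following form ([Dem85, \S2 and \S3]; see also [MM07, \S3.2]). Let $E$ be a holomorphic Hermitian line bundle with Chern form $\theta$ on a Hermitian manifold, and let $\Omega$ be a relatively compact open set with smooth boundary. Let $N^j_k(\Omega,\,\lambda)$ be the number of eigenvalues $\leq k\lambda$ of the quadratic form $\|\db s\|^2+\|\db^{\star}s\|^2$ on $E^k$-valued $(0,\,j)$-forms on $\Omega$, with Dirichlet boundary condition. Then the lower and upper limits of $n!\,k^{-n}N^j_k(\Omega,\,\lambda)$ as $k\rightarrow+\infty$ both tend to $\int_{\Omega\cap X(\theta,\,j)}|\theta^n|$ as $\lambda\downarrow0$.

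The extension to approximately holomorphic bundles goes back to Laeng and Demailly ([Lae02], [Dem10]; see also [LMMQ26, Theorem 2.13]). We include the version we need.

\begin{Lem}\label{Lem:spectral}
Let $\theta$ be a smooth closed real $(1,\,1)$-form on $X$. Let $L_k$ be $C^\infty$ Hermitian line bundles with unitary connections $\nabla_k$ such that the forms $\frac{i}{2\pi}\nabla_k^2-k\theta$ are uniformly bounded. Put $D=\nabla_k^{0,1}$, and let $N^j_k(\lambda)$ be the number of eigenvalues $\leq k\lambda$ of $Q_k(s)=\|Ds\|^2+\|D^{\star}s\|^2$ on $L_k$-valued $(0,\,j)$-forms. Then the lower and upper limits of $n!\,k^{-n}N^j_k(\lambda)$ as $k\rightarrow+\infty$ both tend to $M_j(\theta)$ as $\lambda\downarrow0$.
\end{Lem}

\noindent {\it Proof.} On a coordinate ball, $\theta$ is the Chern form of a metric on the trivial holomorphic line bundle $E$. By the Poincar\'e lemma, $\frac{i}{2\pi}\nabla_k^2-k\theta$ has a uniformly bounded real primitive there. So $L_k$ is isometric to $E^k$ on the ball in such a way that $D-\db$ is a uniformly bounded operator of order zero. The square roots of the two quadratic forms then differ by at most $C\|s\|$.

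Fix $\eta>0$. Choose two finite families $(\Omega_l)$ and $(\Omega'_l)$ of smoothly bounded open sets, each relatively compact in a coordinate ball. We require that the $\Omega_l$ cover $X$, that the $\Omega'_l$ be disjoint, and that in each family the sum of the volumes be within $\eta$ of the volume of $X$. Take real $\zeta_l\in C^\infty_c(\Omega_l)$ with $\sum\zeta_l^2=1$. The map $s\mapsto(\zeta_ls)_l$ is an isometry, and $\sum_lQ_k(\zeta_ls)\leq Q_k(s)+C\|s\|^2$ because $\sum\zeta_l\,d\zeta_l=0$. The minimax principle gives, for fixed $\lambda>0$ and large $k$,
$$\sum_lN^j_k(\Omega'_l,\,\lambda/2)\leq N^j_k(\lambda)\leq\sum_lN^j_k(\Omega_l,\,2\lambda).$$
Let $k\rightarrow+\infty$, then $\lambda\downarrow0$, and finally $\eta\downarrow0$. \hfill $\Box$

\section{Morse inequalities for transcendental classes}\label{section:morse}

\noindent {\it Proof of Theorem \ref{The:morse}.} The integrals $M_j$ do not change under pull-back by a modification, so we may assume that $X$ is K\"ahler. Write $u=v+dd^cf$, adding a constant to $f$ so that $f\geq0$. By Lemma \ref{Lem:cutoff} we may replace $f$ by $f_R$. We thus assume that
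$$f\geq0,\qquad\Supp f\Subset X\setminus P.$$

\noindent {\it Step 1. The line bundles.} Let $e_1,\dots,e_b$ be closed real $2$-forms whose classes form a basis of the image of $H^2(X,\,\Z)$ in $H^2(X,\,\R)$. As $X\setminus P$ is Stein, $e_l^{0,2}=\db\beta_l$ on $X\setminus P$ for some $(0,\,1)$-form $\beta_l$. Let $\zeta$ be a real cut-off function with compact support in $X\setminus P$, equal to $1$ near $\Supp f$. Replacing $e_l$ by $e_l-d(\zeta\beta_l+\zeta\bar\beta_l)$, we may assume that $e_l^{0,2}=0$ on $\Supp f$.

For each $k$ choose $t_{k,\,l}\in[0,\,1)$ such that $kv+\sum_lt_{k,\,l}\,e_l$ represents an integral class. This form equals $\frac{i}{2\pi}\nabla_k^2$ for a unitary connection $\nabla_k$ on a $C^\infty$ Hermitian line bundle $L_k$. Let $A^j$ be the space of smooth $L_k$-valued $(0,\,j)$-forms, and let $D=\nabla_k^{0,1}$. Then $D^2=F_k\wedge\cdot\,$, where $F_k=-2\pi i\sum_lt_{k,\,l}\,e_l^{0,2}$ satisfies
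\begin{equation}\label{eqn:F}
\db F_k=0,\qquad|F_k|\leq C,\qquad F_k=0\ \mbox{ on }\Supp f.
\end{equation}
Write $\|\cdot\|_v$ for the $L^2$ norm on $A^j$, and $\|\cdot\|_u$ for the $L^2$ norm with the extra weight $e^{-2kf}$. The connection $\nabla_k-2k\,\partial f$ is unitary for the second metric, has the same $(0,\,1)$-part $D$, and has Chern form $ku+\sum_lt_{k,\,l}\,e_l$. So Lemma \ref{Lem:spectral} applies to $D$ for both norms, with $\theta=v$ and $\theta=u$ respectively. Let $N^j_{k,\,v}$ and $N^j_{k,\,u}$ be the two counting functions.

\vspace{2ex}

\noindent {\it Step 2. An exact complex.} Although $(A^\bullet,\,D)$ need not be a complex, the mapping cone of its identity becomes one when the curvature is included in the differential. For $-1\leq j\leq n$ put
$${\mathcal C}^j=A^{j+1}\oplus A^j,\qquad{\mathcal D}(s,\,s')=(-Ds-F_k\wedge s',\ \ s+Ds').$$
The relations $D^2=F_k\wedge\cdot\,$ and $\db F_k=0$ give ${\mathcal D}^2=0$. The complex is exact: if ${\mathcal D}(s,\,s')=0$, then $s=-Ds'$ and $(s,\,s')={\mathcal D}(s',\,0)$. It is elliptic, because ${\mathcal D}$ has the same symbol as ${\mathcal D}_0=(-D)\oplus D$.

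Give ${\mathcal C}^j$ the norm defined by $\|(s,\,s')\|^2=\|s\|_v^2+\|s'\|_u^2$. Since $f\geq0$, and by (\ref{eqn:F}),
$$\|s\|_u\leq\|s\|_v,\qquad\quad\|F_k\wedge s'\|_v=\|F_k\wedge s'\|_u\leq C\,\|s'\|_u.$$
Thus ${\mathcal D}-{\mathcal D}_0$ and its adjoint are bounded independently of $k$. Let ${\mathcal N}^j_k(\lambda)$ be the number of eigenvalues $\leq k\lambda$ of ${\mathcal D}{\mathcal D}^{\star}+{\mathcal D}^{\star}{\mathcal D}$ on ${\mathcal C}^j$. The minimax principle gives, for fixed $\lambda>0$ and large $k$,
\begin{equation}\label{eqn:count}
N^{j+1}_{k,\,v}(\lambda/2)+N^j_{k,\,u}(\lambda/2)\leq{\mathcal N}^j_k(\lambda)\leq N^{j+1}_{k,\,v}(2\lambda)+N^j_{k,\,u}(2\lambda).
\end{equation}

By exactness, $0$ is not an eigenvalue. The eigenspaces with eigenvalues $\leq k\lambda$ therefore form an exact finite-dimensional subcomplex. The rank of its differential in degree $q$ is
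$$\sum_{j\leq q}(-1)^{q-j}\,{\mathcal N}^j_k(\lambda)\geq0.$$
Multiply by $n!\,k^{-n}$, let $k\rightarrow+\infty$ and then $\lambda\downarrow0$. By (\ref{eqn:count}) and Lemma \ref{Lem:spectral},
$$0\leq\sum_{j\leq q}(-1)^{q-j}\big(M_{j+1}(v)+M_j(u)\big)=S_{q+1}(v)+S_q(u).$$
This proves the theorem. \hfill $\Box$

\vspace{3ex}

\noindent {\it Proof of Corollary \ref{Cor:hq}.} Theorem \ref{The:morse} gives $\sigma_q(\alpha)\geq-S_{q\pm1}(u)$ for every $u\in\alpha$. So $\sigma_q$ is finite and $\widehat h^q\geq0$.

\vspace{1ex}

$(a)$ We have $\sum_{j\leq q}(-1)^{q-j}\,\widehat h^j=\sigma_q\leq S_q(u)$, and $S_n(u)=(-1)^n\int_X\alpha^n$ does not depend on $u$. The last two inequalities of $(a)$ are
$$-S_{q+1}(u)-S_{q-2}(u)\leq\sigma_q(\alpha)+\sigma_{q-1}(\alpha)\leq S_q(u)+S_{q-1}(u).$$

$(b)$ Since $M_j(-u)=M_{n-j}(u)$, we have $S_q(-u)=S_{n-q-1}(u)+(-1)^{n-q}\int_X\alpha^n$. Taking infima and adding consecutive degrees gives the duality. By definition $\widehat h^0(\alpha)=\inf_{u\in\alpha}M_0(u)$. On a compact K\"ahler manifold this infimum equals $\vol(\alpha)$, by the work of Demailly and Tosatti (see [LMMQ26, Corollary 0.5]).

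\vspace{1ex}

$(c)$ Let $J$ be one of the functionals $S_q$ or $M_q$, and put $I(\alpha)=\inf_{u\in\alpha}J(u)$. Suppose that $\alpha$ has a representative $v$ with $-A\omega\leq v\leq A\omega$. We claim that, for every $t\in\R$,
\begin{equation}\label{eqn:lipschitz}
I(\alpha+t\{\omega\})\leq I(\alpha)+\big((A+|t|)^n-A^n\big)\int_X\omega^n.
\end{equation}
Let $u\in\alpha$, and let $u_R$ be as in Lemma \ref{Lem:cutoff}. By (\ref{eqn:truncation}) there is a smooth form $\omega_R\geq0$ in $\{\omega\}$ that vanishes on $\{\psi\geq-2R\}$. The form $u_R+t\omega_R$ equals $u_R$ on that set and $v+t\omega_R$ on its complement $Z_R$. Hence
$$J(u_R+t\omega_R)\leq J(u_R)+\int_{Z_R}|v^n|+\int_{Z_R}(A\omega+|t|\,\omega_R)^n.$$
The last integral equals $(A+|t|)^n\int_X\omega^n-A^n\int_{X\setminus Z_R}\omega^n$. Letting $R\rightarrow+\infty$ and taking the infimum over $u$ gives (\ref{eqn:lipschitz}).

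This holds for every K\"ahler form $\omega$, and $A$ can be chosen locally bounded in $\alpha$. Since $H^{1,1}(X,\,\R)$ has a basis of K\"ahler classes, $I$ is locally Lipschitz. Finally, for $q>0$ the function $\widehat h^q$ vanishes on the K\"ahler cone by $(a)$, hence on its closure. \hfill $\Box$

\section{Extension of $\omega$-psh functions}\label{section:extension}

Theorem \ref{The:main} allows us to transfer to $X$ the following result on Stein manifolds.

\begin{The}[{[CGZ13, Theorem A]}]\label{The:CGZ}
Let $Z$ be a closed analytic subset of a Stein manifold $M$, let $\tau$ be a continuous psh exhaustion function on $M$, and let $w$ be a psh function on $Z$ with $w<\tau$. For every $c>1$ there is a psh function $\tilde w$ on $M$ such that $\tilde w_{|Z}=w$ and $\tilde w<c\max\{\tau,\,0\}$.
\end{The}

\begin{Lem}\label{Lem:approxext}
Let $g$ be smooth on $X$ with $\omega_g>0$. Let $\varphi$ be a bounded $\omega$-psh function on $Y$, and let $F$ be a continuous function on $Y$, with $\varphi<\min\{g,\,F\}$ on $Y$. Then there is a smooth function $g'<g$ on $X$ such that $\omega_{g'}>0$ and $\varphi<g'<F$ on $Y$.
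\end{Lem}

\noindent {\it Proof.} Replacing $\omega$ by $\omega_g$, we may assume that $g=0$. As $\varphi$ is upper semicontinuous, there is $\eta>0$ such that $\varphi+4\eta<\min\{0,\,F\}$ on $Y$. By Theorem \ref{The:main} and compactness, there are finitely many functions $\psi_l\leq0$ as in that theorem whose polar sets $P_l$ have empty intersection. In particular $\max_l\psi_l$ is bounded.

Fix $c>1$. Apply Theorem \ref{The:CGZ} on $X\setminus P_l$ with $Z=Y\setminus P_l$, $\tau=-\psi_l$ and $w=\varphi+3\eta-\psi_l$, and call $\tilde w_l$ the extension (take $\tilde w_l=-1$ if $Z$ is empty). The function $\Phi_l=c^{-2}\tilde w_l+\psi_l$ is $\omega$-psh on $X\setminus P_l$ and satisfies $\Phi_l\leq(1-c^{-1})\psi_l$. It therefore extends by $-\infty$ on $P_l$ to an $\omega$-psh function on $X$. The function $\Phi=\max_l\Phi_l\leq0$ is $\omega$-psh, and
$$\Phi=c^{-2}(\varphi+3\eta)+(1-c^{-2})\max_l\psi_l\quad\mbox{on } Y.$$
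If $c$ is close enough to $1$, then $\varphi<\Phi-\eta<F$ on $Y$, while $\Phi-\eta<0$ on $X$. By [Dem92] or [BK07], $\Phi-\eta$ is a decreasing limit of smooth functions $g'$ with $\omega_{g'}>0$. By Dini's argument these eventually satisfy $g'<0$ on $X$ and $g'<F$ on $Y$. \hfill $\Box$

\vspace{2ex}

\noindent {\it Proof of Theorem \ref{The:extension}.} We conclude as in [CGZ13]. Put $\varphi_j=\max\{\varphi,\,-j\}$, and choose continuous functions $F_j>\varphi_j$ on $Y$ converging pointwise to $\varphi$. Start from a constant $g_0>\sup_Y\varphi_1$. Lemma \ref{Lem:approxext} gives, by induction, smooth functions $g_j<g_{j-1}$ on $X$ with $\omega_{g_j}>0$ and $\varphi_j<g_j<F_j$ on $Y$. Their decreasing limit equals $\varphi$ on $Y$. It is not identically $-\infty$, so it is $\omega$-psh on $X$. \hfill $\Box$

\vspace{3ex}

\noindent {\bf References.}

{\small
\setlength{\parindent}{0pt}
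\setlength{\parskip}{1ex}

[BK07] Z. B\l ocki, S. Ko\l odziej --- {\it On Regularization of Plurisubharmonic Functions on Manifolds} --- Proc. Amer. Math. Soc. {\bf 135} (2007), 2089-2093.

[Bon98] L. Bonavero --- {\it In\'egalit\'es de Morse holomorphes singuli\`eres} --- J. Geom. Anal. {\bf 8} (1998), 409-425.

[Bou02] S. Boucksom --- {\it On the Volume of a Line Bundle} --- Internat. J. Math. {\bf 13} (2002), 1043-1063.

[BDPP13] S. Boucksom, J.-P. Demailly, M. P\u{a}un, T. Peternell --- {\it The Pseudo-effective Cone of a Compact K\"ahler Manifold and Varieties of Negative Kodaira Dimension} --- J. Algebraic Geom. {\bf 22} (2013), 201-248.

[CT14] T. Collins, V. Tosatti --- {\it An Extension Theorem for K\"ahler Currents with Analytic Singularities} --- Ann. Fac. Sci. Toulouse Math. {\bf 23} (2014), 893-905.

[CGZ13] D. Coman, V. Guedj, A. Zeriahi --- {\it Extension of Plurisubharmonic Functions with Growth Control} --- J. reine angew. Math. {\bf 676} (2013), 33-49.

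[CGZ22] D. Coman, V. Guedj, A. Zeriahi --- {\it On the Extension of Quasiplurisubharmonic Functions} --- Anal. Math. {\bf 48} (2022), 411-426.

[Dem82] J.-P. Demailly --- {\it Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete} --- Ann. Sci. \'Ecole Norm. Sup. {\bf 15} (1982), 457-511.

[Dem85] J.-P. Demailly --- {\it Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie} --- Ann. Inst. Fourier {\bf 35} (1985), 189-229.

[Dem92] J.-P. Demailly --- {\it Regularization of Closed Positive Currents and Intersection Theory} --- J. Algebraic Geom. {\bf 1} (1992), 361-409.

[Dem10] J.-P. Demailly --- {\it Holomorphic Morse Inequalities and Asymptotic Cohomology Groups: a Tribute to Bernhard Riemann} --- Milan J. Math. {\bf 78} (2010), 265-277.

[DS95] J. Duval, N. Sibony --- {\it Polynomial Convexity, Rational Convexity, and Currents} --- Duke Math. J. {\bf 79} (1995), 487-513.

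[HW68] L. H\"ormander, J. Wermer --- {\it Uniform Approximation on Compact Sets in $\C^n$} --- Math. Scand. {\bf 23} (1968), 5-21.

[Lae02] L. Laeng --- {\it Estimations spectrales asymptotiques en g\'eom\'etrie hermitienne} --- Th\`ese, Universit\'e Joseph Fourier, Grenoble (2002).

[LMMQ26] B. Liu, X. Ma, G. Marinescu, X. Qin --- {\it Strong Transcendental Holomorphic Morse Inequality on Compact K\"ahler Manifolds} --- arXiv:2612.11167.

[MM07] X. Ma, G. Marinescu --- {\it Holomorphic Morse Inequalities and Bergman Kernels} --- Progress in Math. {\bf 254}, Birkh\"auser (2007).

[McC21] N. McCleerey --- {\it Plurisupported Currents on Compact K\"ahler Manifolds} --- arXiv e-print (2021).

[Pop06] D. Popovici --- {\it Regularisation of Currents with Mass Control and Singular Morse Inequalities} --- arXiv:math/0603738.

[Tos26] V. Tosatti --- {\it Transcendental Morse Inequality on K\"ahler Manifolds} --- arXiv:2608.30153.

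[Wer82] J. Wermer --- {\it Polynomially Convex Hulls and Analyticity} --- Ark. Mat. {\bf 20} (1982), 129-135.

[WN19] D. Witt Nystr\"om --- {\it Duality between the Pseudoeffective and the Movable Cone on a Projective Manifold}, with an appendix by S. Boucksom --- J. Amer. Math. Soc. {\bf 32} (2019), 675-689.

}

\end{document}
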